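\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
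\newcommand{\cV}{\mathcal{V}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\hb}{\bar{\mathsf{p}}}
\newcommand{\vs}{v_{\mathrm{s}}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\kin}{\mathrm{kin}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Ground State Energy of the Dense Electron Gas to All Orders in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ground state energy of the three-dimensional Coulomb electron gas in the thermodynamic limit has a complete asymptotic expansion at high density, in rational powers of the Wigner--Seitz radius $r_s$ and integer powers of $\log r_s$. To every order, it is given by perturbation theory in the screened interaction of the random phase approximation. We write the partition function as a Gaussian average of a determinant and evaluate it along a random complex trial field. The main ingredients are a Laplace principle for holomorphic integrands with constants independent of the dimension, a stability inequality for the determinant, and the removal of large fields by H\"older's inequality for traces.
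\end{abstract}

\tableofcontents

\section{Introduction and Main Result}

The electron gas, or jellium, consists of $N$ fermions of spin $\frac12$ in a uniform neutralizing background. On the torus $\TT_L=(\RR/L\ZZ)^3$ its Hamiltonian is
\begin{equation}\label{eq:H}
H_N:=\sum_{j=1}^N(-\Delta_{x_j})+\sum_{i<j}v_{\mathrm C}(x_i-x_j)\;,\qquad
v_{\mathrm C}(x):=\frac1{L^3}\sum_{\bq\in\frac{2\pi}L\ZZ^3\setminus\{0\}}\frac{g}{|\bq|^2}e^{i\bq\cdot x}\;,
\end{equation}
acting on $\bigwedge^NL^2(\TT_L;\CC^2)$. In Rydberg units $g=8\pi$. We write the density as $N/L^3=3/(4\pi r_s^3)$ and denote the ground state energy by $E_N(r_s)$. We let $N\to\infty$ at fixed $r_s$, and only afterwards $r_s\to0$.

The filled Fermi ball of radius $k_{\mathrm F}=(9\pi/4)^{1/3}r_s^{-1}$ has energy $\frac35k_{\mathrm F}^2-\frac3{2\pi}k_{\mathrm F}$ per particle. Beyond this approximation, perturbation theory in the Coulomb potential diverges. Macke \cite{Mac50}, Bohm and Pines \cite{BP53}, and Gell-Mann and Brueckner \cite{GB57} understood that screening removes the divergence. This led to the prediction
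\begin{equation}\label{eq:GB}
\frac{E_N(r_s)}N\simeq\frac35k_{\mathrm F}^2-\frac3{2\pi}k_{\mathrm F}+\frac{2(1-\log2)}{\pi^2}\log r_s-0.094+\ldots
\end{equation}
The formula is meant as the beginning of a series, generated by Feynman graphs whose interaction lines are screened in the random phase approximation (RPA). The terms $r_s\log r_s$ and $r_s$ were studied in this way in \cite{DuB59,CM64,EHTY99}; see the review \cite{LG16}. Our main result is that the true energy has such an expansion to all orders.

\begin{theorem}[Main result]\label{thm:main}
There exist rational numbers $-2=\gamma_0<\gamma_1<\ldots$ with $\gamma_j\to\infty$ and real polynomials $\mathcal P_j$ such that, for every $K\in\mathbb N$ and all sufficiently small $r_s$,
\begin{equation}\label{eq:main}
\limsup_{N\to\infty}\bigg|\frac{E_N(r_s)}N-\sum_{\gamma_j\le K}r_s^{\gamma_j}\,\mathcal P_j(\log r_s)\bigg|\le C_K\,r_s^K\;.
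\end{equation}
\end{theorem}

Each coefficient is determined by finitely many graphs with RPA-screened lines; the precise statement is Theorem~\ref{thm:pert}. The same expansion holds for the uniform electron gas of density functional theory and for jellium with Dirichlet boundary conditions (Remark~\ref{rem:UEG}). We do not prove that all exponents are integers, as is usually assumed, and we make no claim about convergence of the series.

\medskip

The thermodynamic limit of jellium was established by Lieb and Narnhofer \cite{LN75}, and the first two terms of \eqref{eq:GB} by Graf and Solovej \cite{GS94}. In the mean-field scaling on a fixed torus, the correlation energy was derived in \cite{HPR20,BNPSS20,BNPSS21,CHN23,CHN24}. Our starting point is the work of Benedikter, Lill, Porta and Schlein \cite{BLPS26}, who took the thermodynamic limit first and proved the RPA upper bound for smooth potentials. The closest result is due to Chen, Ma and Zhao \cite{CMZ26}, who proved the terms displayed in \eqref{eq:GB} for jellium, with a remainder $o(1)$.

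For short-range potentials, renormalized perturbation theory around a Fermi surface is finite at every order \cite{FT90,FST96}. We follow these works in fixing the Fermi surface by a counterterm. Non-perturbative constructions exist in two dimensions \cite{DR00,FKT04,BGM06}. In three dimensions, partial results were obtained in \cite{MR95,DMR01} by means of Hadamard's inequality, a relative of the determinant bound used below.

Our proof uses neither bosonization nor a cluster expansion. Since we allow an error $r_s^K$, it suffices to consider a volume and an inverse temperature that are large powers of $r_s^{-1}$. The partition function is then a Gaussian average of a complex determinant. In place of a trial state we construct a random complex \emph{trial field}, which formally samples this average exactly. For positive weights this is the drift of F\"ollmer \cite{Fol85}, familiar from the Bou\'e--Dupuis formula and the Polchinski flow \cite{BD98,BG20,BBD24}. We show that for complex weights the construction gives the correct answer if the integrand obeys a one-sided bound under real shifts of the trial field. We prove this bound for small shifts. Large fields are removed by a form of Gaussian domination, in the spirit of \cite{DLS78}. The powers and logarithms are finally extracted with a theorem of Cluckers and Miller \cite{CM11}.

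\medskip

Section~\ref{sec:setting} constructs the trial field. Section~\ref{sec:graphs} bounds its perturbative coefficients, and Section~\ref{sec:good} turns these bounds into pathwise estimates. The stability of the determinant is proved in Section~\ref{sec:det}. We evaluate the partition function in Section~\ref{sec:Z} and conclude in Section~\ref{sec:proof}. The appendix removes the regularization.

\paragraph{Notation.}
From now on lengths are measured in units of $k_{\mathrm F}^{-1}$ and energies in units of $k_{\mathrm F}^2$. The Hamiltonian keeps the form \eqref{eq:H}, with density $\rho_0:=(3\pi^2)^{-1}$ and small coupling $g=8\pi/k_{\mathrm F}\propto r_s$. Constants $C,c>0$ do not depend on $g$. They may depend on the parameter $A$ introduced below and on the order of perturbation theory. The letter $M$ denotes exponents that depend only on $A$. We write $X\prec Y$ if $|X|\le C_\varepsilon g^{-\varepsilon}Y$ for all $\varepsilon>0$. For random $X$ this is required of every $L^m$-norm, $m<\infty$. A quantity is \emph{negligible} if it is $O(g^K)$ for all $K$. We set $\langle x\rangle:=1+|x|$.

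\section{Trial Field Construction}\label{sec:setting}

\subsection{Regularization}

We work with the pressure
\[
p_L(\mu,g):=-L^{-3}\inf_{N\ge0}\big(\inf\sigma(H_N)-\mu N\big)\;,\qquad\mu\in[\tfrac12,2]\;.
\]
Let $\zeta$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\zeta^{(j)}|\le C_{j,\varepsilon}(1-\zeta)^{1-\varepsilon}$ for $j\ge1$. The usual construction from $e^{-1/x}$ has this property. Let $\zeta_0$ be a non-increasing, piecewise polynomial $C^{20}$-function with the same values outside $(1,2)$. Let $0\le\zeta_1\in C_c^\infty(\RR^3)$ be radial and positive definite with $\zeta_1(0)=1$.

Fix a large number $A$. Let $\beta=1/T$ and $L$ be the smallest powers of two exceeding $g^{-A}$ and $g^{-A-1}$, respectively, and put
\[
\Lambda:=L^{20}\;,\qquad\delta:=\Lambda^{-20}\;,\qquad
\hat v(\bq):=\frac g{|\bq|^2}\big(1-\zeta(\beta|\bq|)\big)\zeta_1(\bq/\Lambda)\;.
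\]
Let $v$ be the function on $\TT_L$ with Fourier coefficients $\hat v$. With the pair interaction $V=\sum_{i<j}v(x_i-x_j)$, the kinetic energy $H_{\kin}$ and the number operator $\mathcal N$ on Fock space, set
\[
Z(\mu):=\Tr\big(e^{-\delta V}e^{-\delta(H_{\kin}-\mu\mathcal N)}\big)^{\beta/\delta}\;.
\]

\begin{proposition}[Removal of the regularization]\label{prop:reg}
There is $C_0$, independent of $A$, such that for all $L'\ge\beta$ and $\mu\in[\frac12,2]$,
\[
\big|(\beta L^3)^{-1}\log Z(\mu)-p_{L'}(\mu,g)\big|\le g^{-C_0}T^{1/15}\;.
\]
The particle number and the kinetic and interaction energies of a minimizer for $p_{L'}$ are $O(L'^3)$. In particular, $p_{L'}$ is uniformly Lipschitz in $\mu$.
\end{proposition}

The proof is given in Appendix~\ref{app}.

\subsection{Auxiliary Field}

Space-time points are $z=(x,\tau)\in\TT_L\times(\delta\ZZ/\beta\ZZ)$, with $\int\di z:=\delta\sum_\tau\int\di x$ and the bilinear pairing $\langle\phi,\psi\rangle:=\int\phi\psi\,\di z$. Boson and fermion momenta are $q=(q_0,\bq)$ and $k=(k_0,\bk)$. Here $q_0\in2\pi T\ZZ$ and $k_0\in\pi T(2\ZZ+1)$ are taken in $(-\pi/\delta,\pi/\delta]$, and $|q|$ is the norm in $\RR^4$. We write $\int\di q$ for $(\beta L^3)^{-1}\sum_q$, and also for its limit as $L\to\infty$.

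A \emph{field} is a function of $z$ with Fourier support in $\{\hat v>0\}$. Fields form a finite-dimensional space. Let $\partial$ be the backward difference quotient in $\tau$, with symbol $\omega:=(1-e^{-i\delta q_0})/\delta$. We decompose each field as
\begin{equation}\label{eq:gauge}
\phi=a+\partial\chi\;,\qquad
\hat\chi(q):=\zeta\big(1+\beta(|\bq|-1)\big)\frac{\bar\omega}{|\omega|^2+|\bq|^2}\,\hat\phi(q)\;,\qquad\cA[\phi]:=(a,\nabla\chi)\;.
\end{equation}
This change of gauge will remove the singularity of the screened interaction at $|\bq|\ll|q_0|$. For dyadic $Q\in[T,\frac14]$, let $\cA_Q$ be obtained from $\cA$ by the Fourier multiplier $\zeta(|q|/Q)-\zeta(2|q|/Q)$.

Let $\hk_t$ be the kernel of $e^{t\Delta}$ on $\TT_L$. On antiperiodic $\CC^2$-valued functions of $z$, let $\cS(\phi,\nu)$ be the operator that advances time by $\delta$, with kernel
\begin{equation}\label{eq:S}
e^{\delta(1+\nu)}\hk_\delta(x-y)\exp\big(-i\delta a(x,\tau)+i\chi(x,\tau-\delta)-i\chi(y,\tau-\delta)\big)
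\end{equation}
from $(y,\tau-\delta)$ to $(x,\tau)$. The last factor equals $e^{i\chi(x,\tau)}e^{-i\delta\phi(x,\tau)}e^{-i\chi(y,\tau-\delta)}$, so $\chi$ drops out of $\det(1-\cS)$. We write $\cS_0:=\cS(0,0)$, and $\cU(\tau,\sigma)$ for the product of the steps from time $\sigma$ to time $\tau$. Let $\EE_v$ be the Gaussian expectation over real fields with covariance $\hat v$. The Hubbard--Stratonovich transformation gives
\begin{equation}\label{eq:HS}
Z(\mu)=\EE_v\det\big(1-\cS(\phi,\nu)\big)\;,\qquad\nu=\mu-1+\tfrac12v(0)\;.
\end{equation}
The Taylor series of $\log\det(1-\cS(\phi,0))$ has no linear term, since $\hat v(0)=0$. Its quadratic term $-\frac12\langle\phi,\Pi\phi\rangle$ defines the polarization $\Pi(q)$ and the screened interaction
\[
W:=\hat v/(1+\hat v\Pi)\;.
\]

\begin{lemma}[Polarization]\label{lem:Pi}
We have $\Pi\ge0$. Let $n_\bk:=(1+e^{\beta(|\bk|^2-1)})^{-1}$ and $D:=|\bk+\bq|^2-|\bk|^2$. On the support of $\hat v$, up to a negligible error,
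\begin{equation}\label{eq:Pi}
\Pi(q)=\sum_{q_0'\in q_0+\frac{2\pi}\delta\ZZ}2\int\frac{\di\bk}{(2\pi)^3}\;\frac{n_\bk-n_{\bk+\bq}}D\cdot\frac{D^2}{D^2+q_0'^2}\;.
\end{equation}
This function is comparable to $|\bq|^2/|q|^2$ for $|\bq|\le6$ and is at most $C|\bq|^{-2}$ otherwise. The associated $W$ satisfies $\partial_\bq^\alpha W\prec\beta^{2+|\alpha|}$.
\end{lemma}

\begin{proof}
The Fourier transform in discrete time of the free density correlation is \eqref{eq:Pi} with a lattice sum over $\bk$, and every term is non-negative. The first factor is an average of the derivative of the Fermi function. The second equals $1$ unless $|q_0'|\ge2\pi T$. Hence each momentum derivative costs $C\beta$. Since $L\ge\beta/(2g)$, Poisson summation replaces the sum by the integral. For $|\bq|\le6$ we have $|D|\le C|\bq|\langle\bk\rangle$. For $|\bq|\ge6$ we have $|D|\asymp|\bq|^2$, except in the exponentially small tails of the Fermi function. This proves the upper bounds, and the same bounds for $\beta^{-|\alpha|}\partial^\alpha_\bq\Pi$.

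Each term of \eqref{eq:Pi} is an average over the chemical potential, concentrated within $O(T)$ of $1$, of zero-temperature polarizations. At chemical potential $1$ this is the Lindhard function
\begin{equation}\label{eq:Lind}
\Pi_0(q)=\frac1{4\pi^2}\bigg[1+\frac{1-y^2+u^2}{4y}\log\frac{(1+y)^2+u^2}{(1-y)^2+u^2}-\sum_\pm u\arctan\frac{1\pm y}u\bigg]\;,
\end{equation}
where $y=|\bq|/2$ and $u=|q_0|/(2|\bq|)$. It is at least $c(1+u^2)^{-1}$ for bounded $y$, which gives the lower bound. By the choice of $\zeta$ we now have $\partial_\bq^\alpha(\hat v\Pi)\prec\beta^{|\alpha|}(1+\hat v\Pi)$, and the bound on $W$ follows.
\end{proof}

\subsection{Screened Perturbation Theory and the Trial Field}

We equip real fields with the Euclidean norm $|h|^2:=\langle h,W^{-1}h\rangle$. Gradients with respect to fields and the bilinear dot product refer to this norm. Lemma~\ref{lem:Pi} and \eqref{eq:gauge} imply
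\begin{equation}\label{eq:norm}
\|\cA[h]\|_2^2+g^{-1}\|\nabla h\|_2^2\le C|h|^2\;.
\end{equation}
Let $(B_t)_{t\in[0,1]}$ be a standard Brownian motion in this space, so that $B_1$ has covariance $W$. We write $\EE_t$ for the conditional expectation given the path up to time $t$.

Let $\vs$ be the function on $\RR^3$ with $\hat\vs:=(1-\zeta_0(|\bq|/3))\hat v$. With a formal parameter $s$, define
\begin{equation}\label{eq:V}
\begin{aligned}
\nu(s)&:=\tfrac12s^2\vs(0)+\sum_{n\ge1}s^{2n}\nu_n\;,\\
\cV_s(\phi)&:=\log\frac{\det(1-\cS(s\phi,\nu(s)))}{\det(1-\cS_0)}+\frac{s^2}2\langle\phi,\Pi\phi\rangle\;,\qquad
\log\EE e^{\cV_s(B_1)}=:\beta L^3\sum_{n\ge1}s^{2n}\tilde P_n\;.
\end{aligned}
\end{equation}
The real counterterms $\nu_n$ are fixed by \eqref{eq:ren} below, which keeps the Fermi surface at $|\bk|=1$. The coefficient $\tilde P_n$ is the sum of the connected vacuum graphs of order $n$ in $W$ in which no line carries a bare polarization bubble, with $\nu_j$ counted as order $j$. Put
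\[
P_0:=\frac{\log\det(1-\cS_0)}{\beta L^3}\;,\qquad P_1:=\tilde P_1-\frac12\int\log(1+\hat v\Pi)\,\di q\;,\qquad P_n:=\tilde P_n\quad(n\ge2)\;,
\]
and $\mu_n:=1+\frac12(\vs(0)-v(0))+\nu_1+\ldots+\nu_n$.

\begin{theorem}[Screened perturbation theory is asymptotic]\label{thm:pert}
For every $n\ge1$ and every sufficiently large $A$ there is $C$ such that, for small $g$,
\[
\sup_{L'\ge\beta}\big|p_{L'}(\mu_n,g)-(P_0+\ldots+P_n)\big|\le Cg^{n/3}\;.
\]
\end{theorem}

To define the trial field, let $\cV_{s,t}(\phi):=\log\EE\exp\cV_s(\phi+B_{1-t})$ and solve
\[
\Phi_t=B_t+\int_0^tu_{t'}\,\di t'\;,\qquad u_t=\nabla\cV_{s,t}(\Phi_t)
\]
in formal power series. The solution is unique because $\nabla\cV_s=O(s^3)$, and each coefficient lies in a finite sum of Wiener chaoses. The \emph{trial field} is $\Phi:=\Phi_1$. Since $e^{\cV_{s,t}}$ solves the backward heat equation, It\^o's formula gives, order by order,
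\begin{equation}\label{eq:ito}
u_t=\EE_t\nabla\cV_s(\Phi)\;,\qquad
\cV_s(\Phi)-\int_0^1u\cdot\di B-\frac12\int_0^1u\cdot u\,\di t=\beta L^3\sum_{n\ge1}s^{2n}\tilde P_n\;,
\end{equation}
as well as $\EE\,O(\Phi)=\EE[O(B_1)e^{\cV_s(B_1)}]/\EE e^{\cV_s(B_1)}$ for polynomials $O$.

\section{Bounds on Feynman Graphs}\label{sec:graphs}

To separate short from long distances, we introduce the probability generating function
\[
\mathsf f(y):=\Big(\frac{100\delta y}{1+100\delta-y}\Big)^{12}
\]
and the operators
\begin{equation}\label{eq:TG}
\begin{gathered}
\cT:=\mathsf f(\cS)\;,\qquad\cT_0:=\mathsf f(\cS_0)\;,\qquad\cC:=\cT_0(1-\cT_0)^{-1}\;,\\
\sE:=(1-\cT+\cT_0)^{-1}\;,\qquad G:=\cC\big(1-(\sE-1)\cC\big)^{-1}\;.
\end{gathered}
\end{equation}
They satisfy $(1-\cT)^{-1}=\sE+\sE G\sE$. We evaluate all quantities at $(s\Phi,\nu(s))$ and write $[X]_j$ for the coefficient of $s^j$. Put $\hb_t:=\hk_t+\delta$. The goal of this section is the following estimate.

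\begin{proposition}[Perturbative bounds]\label{prop:graphs}
We have $\nu_n\prec g^{(n+1)/3}$ and, uniformly in the arguments,
\begin{enumerate}
\item[(a)] $[\cU(x,\tau;y,\sigma)]_j\prec g^{j/6}\,\hb_{\tau-\sigma}(x-y)$ for $0<\tau-\sigma\le1$;
\item[(b)] $\|[G]_j(z,\cdot)\|_2\prec g^{j/6}$;
\item[(c)] $[\cA_Q(z)]_j\prec g^{j/12}Q$;
\item[(d)] $|[u_1]_j|\prec g^{j/6}(\beta L^3)^{1/2}$, and $P_n\prec g^{n/3}$ for $n\ge2$.
\end{enumerate}
\end{proposition}

\subsection{Graph Expansion}

The zeros of $1-\mathsf f$ are $(1+100\delta)/(1+100\delta\varpi)$ with $\varpi^{12}=1$. Thus $(1-\mathsf f(y))/(1-y)$ has no zeros or poles in $|y|\le e^{10\delta}$. Set
\[
d(k):=\min\big\{1,\,|ik_0+|\bk|^2-1|\big\}\;,\qquad\fc(k):=\langle k\rangle^{-5}/d(k)\;.
\]
For $|k-k'|\le2\pi T$, the symbol of $\cC$ obeys
\begin{equation}\label{eq:C}
|\cC(k)|\le Cd(k)\fc(k)^2\le C\fc(k)\;,\qquad|\cC(k)-\cC(k')|\le C|k-k'|\,\fc(k)^2\;.
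\end{equation}
Moreover, $\log\det(1-\cT)-\log\det(1-\cS)=\sum_jc_j\tr\cS^j$ with $|c_j|\le Ce^{-10\delta j}$, and the traces vanish for $j\delta<\beta$. Its Taylor coefficients are therefore negligible. So we may replace the logarithm in \eqref{eq:V} by
\[
-\sum_{j\ge1}\frac1j\tr\big((1+\cC)(\cT-\cT_0)\big)^j\;.
\]

By \eqref{eq:S}, $\cT$ is an integral over Brownian paths $\gamma$ of random duration $t$, with weight $e^{(1+\nu)t-i\phi[\gamma]}$, where
\begin{equation}\label{eq:wilson}
\phi[\gamma]:=\sum_\sigma\big(\delta a(\gamma_\sigma,\sigma)-\chi(\gamma_\sigma,\sigma-\delta)+\chi(\gamma_{\sigma-\delta},\sigma-\delta)\big)\;.
\end{equation}
The duration has a finite moment $\EE e^{60t}$. A \emph{vertex} is a Taylor coefficient of $\cT-\cT_0$, that is, a path carrying boson legs $\phi[\gamma]$ and counterterms. Vertices joined by the term $1$ in $1+\cC$ concatenate to a longer path, which we call a \emph{strand}. A fermion loop without a $\cC$-line must wind around the time circle. Such loops are negligible, and we discard them.

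Iterating $\Phi=B_1+\int_0^1\EE_t\nabla\cV_s(\Phi)\,\di t$ expresses $\Phi$ as a sum over rooted trees of fermion loops. Each loop has a parameter $t\in[0,1]$ and is attached to its parent by a $W$-line. The remaining legs carry $B_1$. We represent each $\EE_t$ by resampling $B$ after time $t$ and apply Wick's rule. Two legs are then joined by $t_*W$. Here $t_*$ is the smallest parameter of a loop that is an ancestor of exactly one of the two legs, counting the loops that carry them, and $t_*=1$ if there is no such loop. In this way every moment in Proposition~\ref{prop:graphs} becomes a finite sum of connected Feynman graphs with bounded weights. Each graph has a \emph{root}:
\begin{itemize}
\item For the $2m$-th moment in (a), the root consists of $2m$ Brownian bridges from $(y,\sigma)$ to $(x,\tau)$. We lift them to $\RR^3$ and factor out the heat kernel. Lifts with endpoints more than $g^{-\varepsilon}$ apart are negligible.
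\item In (b), it consists of $2m$ open fermion lines starting at $z$. Their other ends are glued in pairs at $m$ points of valence two, the \emph{joints}.
\item In (c), it consists of $2m$ boson legs at $z$.
\item For $\EE|[u_1]_j|^2$, the two top loops are joined by a marked line, and one of them is the root. For $P_n$ we use $s\partial_s\log\EE e^{\cV_s}=\EE(s\partial_s\cV_s)(\Phi)$, so the root is a loop with a marked vertex.
\end{itemize}
Half of the copies in a moment are complex conjugated, which does not affect the estimates.

Each graph is bounded by a power of $g^{-1}$, and each derivative in a spatial momentum costs $\prec\beta$. By Poisson summation, we may and do replace all sums over spatial momenta by integrals. The graphs are then rotation invariant. A boson line whose removal disconnects the graph has $\bq=0$, so such graphs vanish. By \eqref{eq:V}, loops with just two legs and no counterterm are absent.

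\subsection{Vertex Bounds and Spanning Trees}

We split $W=\hat\vs+(W-\hat\vs)$ into \emph{short} and \emph{long} lines. A short line with both ends on one vertex has $t_*=1$, and its equal-time contribution cancels the term $\frac12s^2\vs(0)$ of $\nu(s)$. We omit both. A \emph{cluster} is a maximal set of strands connected by short lines. The roots in (a) and (c) count as connected. Define
\[
\mathsf e(q):=\frac{|\bq|+|\bq|^2}{|\bq|+|\bq|^2+|q_0|}\;,\qquad
\mathsf w(\bq):=g+\min\Big\{1,\frac g{|\bq|^2}\Big\}\;,\qquad
\fm(q):=\frac{\langle\bq\rangle^{-3/2}}{\langle\bq\rangle^4+q_0^2}\;.
\]
Lemma~\ref{lem:Pi} gives
\begin{equation}\label{eq:long}
|W-\hat\vs|\,\mathsf e^2\le C\langle\bq\rangle^{-1/2}\,\mathsf w\,\fm\;.
\end{equation}

\begin{lemma}[Cluster bound]\label{lem:cluster}
As a function of its external momenta, a cluster with $n$ short lines is $\prec g^n\prod|\nu_{n_i}|\prod\mathsf e(q_l)$, where the products run over its counterterms and its long legs. The same holds for the derivative in a momentum flowing along its strands.
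\end{lemma}

\begin{proof}
Let $\phi=e^{iq\cdot z}$ in \eqref{eq:wilson}. The sum $\sum_\sigma e^{iq_0\sigma}(e^{i\bq\cdot\gamma_\sigma}-e^{i\bq\cdot\gamma_{\sigma-\delta}})$ is the integral of a bounded deterministic function against the semimartingale $e^{i\bq\cdot\gamma}$. Its $L^m$-norms are thus $O(|\bq|+|\bq|^2)$. This gives $\|\phi[\gamma]\|_{L^m}\le C\mathsf e(q)$, by \eqref{eq:gauge} if $|\bq|\le1$ and by summation by parts otherwise. Here and below, constants grow polynomially with the durations and, for bridges, with the distance between the endpoints.

A short line between two strands contributes $\delta\sum_\sigma\vs(\gamma_\sigma-\gamma'_\sigma)$, where
\begin{equation}\label{eq:short}
|\vs(x)|\le Cg\min\{\Lambda,|x|^{-1}\}^{3/2}\langle x\rangle^{-6}\;.
\end{equation}
A Gaussian vector $X$ of variance $t$ and arbitrary mean has $\EE|X|^{-3/2}\le Ct^{-3/4}$, which is integrable in $t$. By the Markov property, $\delta\sum_\sigma\min\{\Lambda,|\gamma_\sigma-\gamma_\sigma'|^{-1}\}^{3/2}$ has bounded moments of all orders, uniformly in the starting points. The $L^m$-norms of the line are hence at most $Cg\langle x\rangle^{-6}$, where $x$ is the offset between the starting points. The line vanishes unless the two time intervals overlap. A remaining short line from a strand to itself requires a duration of at least $\beta$, which has exponentially small weight.

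Now apply H\"older's inequality, integrate the offsets along a spanning tree of short lines, and sum over the durations. A momentum derivative inserts the space-time displacement of a strand, which has all moments.
\end{proof}

A \emph{node} is a maximal set of clusters connected by long lines. In (b), the point $z$ and the joints are nodes as well. The \emph{reduced graph} has the nodes as vertices and the $\cC$-lines as edges. Its \emph{root node} contains the bridges, the point $z$, or the mark. All its degrees are even, so every cut contains an even number of edges.

\begin{lemma}[Two spanning trees]\label{lem:trees}
Suppose that the reduced graph has edge-disjoint spanning trees $\mathsf T_1,\mathsf T_2$. Assign $\fc$ to their edges, $\fc+\fc^2$ to the other edges, and $\fm$ to the long lines. Let $l_1,\ldots,l_n$ be long lines whose joint removal leaves the graph connected. Then the integral of the product of these functions over the loop momenta, restricted to $|\bq_{l_i}|\le r_i\le1$, is $\prec\prod_ir_i^2$.
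\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and symmetry, it suffices to treat the integral with $1$ on $\mathsf T_1$ and $\fc^2$ on $\mathsf T_2$. Extend $\mathsf T_1$ by long lines to a spanning tree of the clusters, and use $\fm\le1$ on these lines. The momenta outside this tree are independent variables, with a product of the measures $\fc\,\di k$, $\fc^2\di k$ and $\fm\,\di q$. Note that
\[
T\sum_{k_0}\fc(k)^2\le C\langle\bk\rangle^{-5}\big(T+||\bk|^2-1|\big)^{-1}\;.
\]
Hence each of these measures has mass $\prec1$, and mass $\prec r^2$ on any set $\{|\bk-\bk'|\le r\}$.

The $\bq_{l_i}$ are affine functions of the variables, with independent linear parts. Order them so that $r_1\le\ldots\le r_n$. Subtracting multiples of earlier functions, we obtain constraints $|\bq_i'|\le Cr_i$, where $\bq_i'$ involves a variable that occurs in no $\bq_j'$ with $j>i$. Integrate over these variables in order.
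\end{proof}

We will use the theorem of Nash-Williams and Tutte \cite{NW61,Tut61}: a multigraph has two edge-disjoint spanning trees if every partition of its vertices into $n+1$ classes is crossed by at least $2n$ edges.

\subsection{Renormalization}

An \emph{insertion} is a set of nodes that contains neither the root node nor a joint and is left by exactly two edges. If two insertions overlap or are adjacent, their union is an insertion, because all cuts have at least two edges. Replacing each maximal insertion and its two edges by a single edge yields the \emph{skeleton}, which has no insertions.

The two edges of an insertion lie on one fermion line. Every loop is connected to the root through its ancestors. An insertion therefore consists of a segment of this line, not containing its parent leg, together with all descendants of the legs on the segment. The weights $t_*$ inside and outside the insertion depend on disjoint sets of parameters. Summing over all graphs with a given skeleton thus replaces $\cC$ on each edge by
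\[
\cD:=\EE\,G=\sum_{n\ge0}s^{2n}\cD_n=\cC+\cC\Sigma\cC+\cC\Sigma\cC\Sigma\cC+\ldots
\]
Here $\Sigma=\sum_{n\ge1}s^{2n}\Sigma_n$ is the sum of the amputated two-point graphs that cannot be disconnected by cutting one $\cC$-line.

We call the counterterms $\nu_n$ and the edges $\cD_n$, $n\ge1$, \emph{decorations} of order $n$. The only constraint in the resummation is that a loop with two legs must carry a decoration. The \emph{order} of a decorated skeleton is the number of boson lines plus the orders of the decorations.

\begin{lemma}[Power counting]\label{lem:power}
Consider a decorated skeleton of order $n$ whose reduced graph has two edge-disjoint spanning trees. Suppose that its decorations obey $\nu_j\prec g^{(j+1)/3}$ and $\cD_j\prec g^{(j+1)/3}\fc$. If the root carries $n_R$ legs and decorations in total, then the value of the skeleton is $\prec g^{(n+n_R)/3}$. On edges outside the two trees, $\fc$ may be replaced by $\fc^2$.
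\end{lemma}

\begin{proof}
Let there be $n_B$ boson lines, $n_F$ loops other than the root, and $n_D$ decorations. Each of these loops has three or more legs, or two legs and a decoration. Thus $3n_F\le2n_B+n_D-n_R$.

Select $n_F$ boson lines that connect all loops to the root. Each of the other $n_B-n_F$ lines gains a factor $g$. For short lines this is Lemma~\ref{lem:cluster}. For long lines it follows from \eqref{eq:long}, Lemma~\ref{lem:trees}, and
\[
\mathsf w(\bq)\le Cg+Cg\sum_{r}r^{-2}\,\mathbf 1(|\bq|\le r)\;,
\]
where $r$ runs over the dyadic numbers in $[\sqrt g,1]$. The total exponent of $g$ is
\[
n_B-n_F+\tfrac13(n-n_B+n_D)\ge\tfrac13(n+n_R)\;.\qedhere
\]
\end{proof}

We fix the counterterms by
\begin{equation}\label{eq:ren}
\re\Sigma_n(k_*)=0\;,\qquad k_*:=(\pi T,\bk_*)\;,\quad|\bk_*|=1\;.
\end{equation}

\begin{lemma}[Dressed propagator]\label{lem:self}
Condition \eqref{eq:ren} determines real numbers $\nu_n\prec g^{(n+1)/3}$. For $n\ge1$ and $|k-k'|\le2\pi T$,
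\[
\cD_n(k)\prec g^{(n+1)/3}d(k)\fc(k)^2\;,\qquad\cD_n(k)-\cD_n(k')\prec g^{(n+1)/3}|k-k'|\,\fc(k)^2\;.
\]
\end{lemma}

\begin{proof}
We use induction on $n$. Write $\Sigma_n=\nu_n\kappa+\Sigma_n'$, where $\kappa$ is the symbol of $\partial_\nu\cT$ at $(0,0)$. It is bounded and Lipschitz, and $\kappa(k_*)=\frac{12}{100}+o(1)$. The term $\Sigma_n'$ is a sum of skeletons with decorations of order less than $n$, whose root is the open line.

Join the two external legs of such a skeleton by an extra edge. A cut with two edges cannot contain the extra edge, by irreducibility. Nor can it avoid the extra edge, since there are no insertions. So all cuts have at least four edges, and a partition into $j+1\ge2$ classes is crossed by at least $2j+2$ edges. Two edge-disjoint spanning trees therefore remain after deleting the extra edge and any one further edge.

Lemma~\ref{lem:power} with $n_R\ge1$ gives $\Sigma_n'\prec g^{(n+1)/3}$. To estimate $\Sigma_n'(k)-\Sigma_n'(k')$, route the external momentum along the open line and telescope. The difference falls either on a cluster or on one edge. In the second case it produces $|k-k'|\fc^2$, and we choose the trees to avoid that edge. Hence the Lipschitz constant of $\Sigma_n'$ is $\prec g^{(n+1)/3}$. The bound on $\nu_n$ follows, and $\Sigma_n$ obeys the same two bounds as $\Sigma_n'$.

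The kernel of $\Sigma_n$ is real and rotation invariant, so $\Sigma_n(-k_0,\bk)=\overline{\Sigma_n(k_0,\bk)}$. With \eqref{eq:ren} this gives $\Sigma_n(k_*)\prec g^{(n+1)/3}T$, and then $\Sigma_n(k)\prec g^{(n+1)/3}d(k)$ for all $k$. Insert this and \eqref{eq:C} into the series for $\cD$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:graphs}}

In (a), (c) and (d), all cuts of a skeleton have at least four edges, so the two trees exist. In (b), consider a partition with $n$ classes besides the root class, and suppose that $n'$ of them are left by only two edges. Each of these contains a joint. The $m$ fermion circuits through $z$ are edge-disjoint and contain one joint each, so at least $2n'$ edges leave the root class. The number of crossing edges is thus at least $\frac12(4n-2n'+2n')=2n$, and again the two trees exist.

The $2m$-th moment of a coefficient of $s^j$ has order $mj$. Lemmas~\ref{lem:power} and~\ref{lem:self} now give (a), (b) and (d). For $u_1$, the position of the root contributes a factor $\beta L^3$, and higher moments follow from hypercontractivity.

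In (c), the root legs have symbols bounded by $C\mathsf e(q)\mathbf 1(|\bq|\le2Q)$. Each component of the graph without its root is attached by at least two lines. In the proof of Lemma~\ref{lem:power}, select only one root line per component. Then at least $m$ root lines are not selected, and on $m$ of them we use Lemma~\ref{lem:trees} to gain $Q^2$ instead of $g$. Since $n_R=2m$, we get $[\cA_Q(z)]_j\prec g^{(j-1)/6}Q$, which suffices for $j\ge2$. For $j=1$ the variable is Gaussian, with variance at most $CgQ^2$ because $W\le\hat v$.\qed

\section{Pathwise Bounds on the Trial Field}\label{sec:good}

From now on we truncate $u$ and $\nu(s)$ at degree $2n_*$, where $n_*$ is large depending on $A$. Then $u$ is a martingale, $\di u=\sH\,\di B$ with a continuous matrix process $\sH$, and $\Phi:=B_1+\int_0^1u\,\di t$ is a complex random field. For $\sigma\in\delta\ZZ$, let $\sG$ be the matrix of blocks of $(1-\cS)^{-1}$ between the times in $\sigma+\ZZ$. Norms of its kernel refer to the counting measure in time. Put
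\[
b:=g^{1/30}\;,\qquad\Gamma:=g^{-1/2000}\;.
\]

\begin{proposition}[Good event]\label{prop:good}
There is an event $\cG$, whose complement has negligible probability, on which the following holds. For complex $|s|\le g^{-1/9}$, the operator $1-\cS(s\Phi,\nu(s))$ is invertible, and for all $\sigma$,
\begin{equation}\label{eq:good1}
|\cU(x,\tau;y,\sigma)|\le C\hb_{\tau-\sigma}(x-y)\quad(0<\tau-\sigma\le1)\;,\qquad\sup_z\|(\sG-1)(z,\cdot)\|_2\le\Gamma\;.
\end{equation}
At $s=1$ we have $\|\cA_Q[\Phi]\|_\infty\le b^2Q$ for all $Q$, $\int_0^1\|\sH\|^2\di t\le g^{-M}$, and
\begin{equation}\label{eq:good2}
|u_1-\nabla\cV_1(\Phi)|+\Big|\cV_1(\Phi)-\int_0^1u\cdot\di B-\frac12\int_0^1u\cdot u\,\di t-\beta L^3\sum_{n=1}^{n_*}\tilde P_n\Big|\le g\;.
\end{equation}
\end{proposition}

\begin{proof}
Fix a small $\varepsilon>0$. Spatial derivatives of the coefficients in Proposition~\ref{prop:graphs} are bounded by powers of $g^{-1}$ in every $L^m$. By Markov's inequality and a union bound over a fine grid, its estimates hold pathwise with a loss $g^{-\varepsilon}$, for all arguments and all $j\le2n_*+1$, outside an event of negligible probability. The Burkholder--Davis--Gundy inequalities extend (d) to $\sup_t|u_t|$, $(\int\|\sH\|^2)^{1/2}$ and $\int u\cdot\di B$. This proves the bounds on $\cA_Q$ and $\sH$.

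We pass from Taylor coefficients to functions as follows. Let $X(s)$ be holomorphic with values in a Banach algebra, and let $Y$ be the Taylor polynomial of $X^{-1}$ of degree $2n_*$. Suppose that both are bounded by $g^{-M}$ for $|s|\le g^{-\alpha}$. By the Schwarz lemma, $XY-1$ and $YX-1$ are $O(g^{2n_*(\alpha-\alpha')-2M})$ for $|s|\le g^{-\alpha'}$, where $\alpha'<\alpha$. So on the smaller disc $X^{-1}$ exists and equals $Y$ up to any prescribed power of $g$, if $n_*$ is large.

For the field $B_1$, the variances of $a(z)$ and $\nabla\chi(z)$ are at most $C\Lambda/\delta$ and $C$, respectively. Also $|\Phi-B_1|\le L^2$ for $|s|\le g^{-1/7}$. Outside another event of negligible probability, the kernel \eqref{eq:S} is therefore at most $C\hk_{2\delta}$ on this disc. Apply the observation to $1-\cS$ restricted to a time interval of length one, in the algebra of bounded kernels with a unit adjoined. By (a),
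\[
|\cU(x,\tau;y,\sigma)-e^{\tau-\sigma}\hk_{\tau-\sigma}(x-y)|\le g^{1/30}\,\hb_{\tau-\sigma}(x-y)\qquad\text{for }|s|\le g^{-1/8}\;.
\]
On $L^1$ and $L^\infty$, this implies $\|\cS^j\|\le Ce^{2j\delta}$, $\|\cT-\cT_0\|\le\frac12$ and $\|\sE\|\le2$. The distribution of durations in $\cT$ has density $O(t^{11})$ at small $t$. Hence the rows of $\cT$, and those of $\sE-1=(\cT-\cT_0)\sE$, are bounded in $L^2(\di z)$.

Next apply the observation to $1-(\sE-1)\cC$ on $L^2$, whose formal inverse is $1+(\sE-1)G$. By (b), the rows of $G$ have norm at most $Cg^{-\varepsilon}$ for $|s|\le g^{-1/9}$. Now
\[
(1-\cS)^{-1}=\mathcal R+(\sE-1+\sE G\sE)\mathcal R\;,\qquad\mathcal R:=\frac{1-\mathsf f(\cS)}{1-\cS}=1+\sum_{j\ge1}r_j\cS^j\;,
\]
with $0\le r_j\le Ce^{-50j\delta}$. Restrict to the times in $\sigma+\ZZ$. The rows of $\mathcal R-1$ are then bounded in $L^2$. Multiplication by $\mathcal R$ maps rows in $L^2(\di z)$ boundedly to rows that are square summable over $\sigma+\ZZ$. This proves \eqref{eq:good1}.

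Finally, the derivative of $\log\det(1-\cS)$ in the direction $(h,\nu')$ is
\[
\delta\tr\big((ih-\nu')\cS^2(1-\cS)^{-1}\big)\;.
\]
So $\nabla\cV_s(\Phi)$ is bounded by $g^{-M}$ on the disc, and so is $\cV_s(\Phi)$, by integration in $s$. By \eqref{eq:ito}, the two expressions in \eqref{eq:good2} are the values at $s=1$ of holomorphic functions that vanish to order $2n_*$ at $0$. The Schwarz lemma concludes the proof.
\end{proof}

\section{Stability of the Determinant}\label{sec:det}

For dyadic $Q\in[T,\frac18]$, a point $z$ of the space-time grid of spacing $(2Q)^{-1}$, and a component $i\in\{0,\ldots,3\}$, set
\[
\ell_\alpha(\phi):=\frac{\cA_Q[\phi]_i(z)}{bQ}\;,\quad\alpha=(Q,z,i)\;,\qquad\cL(h):=\sum_\alpha\ell_\alpha(h)^2\,\mathbf 1(|\ell_\alpha(h)|>1)\;.
\]
There are at most $\beta L^3$ indices $\alpha$.

\begin{proposition}[Stability]\label{prop:det}
On $\cG$, every real field $h$ satisfies
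\[
\re\big(\cV_1(\Phi+h)-\cV_1(\Phi)-\nabla\cV_1(\Phi)\cdot h\big)\le\tfrac18|h|^2+g^{-M}\cL(h)\;.
\]
\end{proposition}

In this section $a$, $\chi$ and $\cA=(a,\mathbf A)$ refer to $h$, while $\cS$, $\cU$ and $\sG$ refer to $(s\Phi,\nu(s))$ with $|s|\le g^{-1/9}$.

\subsection{Reduction to Unit Time Steps}

By averaging, we may choose the origin of time so that
\begin{equation}\label{eq:offset}
\delta\sum_{\tau\notin\ZZ}(\tau-\lfloor\tau\rfloor)^{-1/2}\|\nabla h(\cdot,\tau)\|_2^2\le C\|\nabla h\|_2^2\;.
\end{equation}
Let $\mathfrak H_0$ and $\mathfrak H_1$ be the functions supported at integer and at non-integer times, with squared norms $\sum_n\|f(n)\|_2^2$ and $\delta^{-1}\sum_\tau\|f(\tau)\|_2^2$. Let $\sA$ be the operator on $\mathfrak H_0$ with blocks $\cU(n+1,n)$, so that $\sG=(1-\sA)^{-1}$. For $n\le\sigma<\tau\le n+1$ put
\[
\Theta(x,\tau;y,\sigma):=\delta a(x,\tau)+\delta\sum_{\sigma<\tau'<\tau}a(y,\tau')-\int_y^x\mathbf A(\cdot,\tau-\delta)\cdot\di l\;,
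\]
where the integral is along a shortest segment. This expression is linear in $\cA$ and makes sense for any four-component function. By the Cauchy--Schwarz inequality and the Sobolev inequality in time,
\begin{equation}\label{eq:Theta}
\sum_n\max_{n\le\sigma<\tau\le n+1}\int\hb_{\tau-\sigma}(x-y)\langle x-y\rangle\,\Theta^2\,\di x\,\di y\le C\big(\|\cA\|_2^2+\|\partial\mathbf A\|_2^2\big)\;.
\end{equation}
For $\cA=\cA[h]$ the right-hand side is at most $C|h|^2$, by \eqref{eq:norm} and $\|\partial\nabla\chi\|_2\le\|\nabla h\|_2$. We write $\circ$ for the pointwise product of kernels.

\begin{lemma}[Determinant ratio]\label{lem:ratio}
We have $\det(1-e^{-i\delta h}\cS)/\det(1-\cS)=\det(1+X)$ on $\mathfrak H_0\oplus\mathfrak H_1$, where
\[
X=\big(\sA\circ(1-e^{-i\Theta})\big)\sG\oplus0+X_{\mathrm{err}}\;,\qquad\|X_{\mathrm{err}}\|_{\HS}\le C\Gamma g^{1/2}|h|\;,
\]
and $\tr X_{\mathrm{err}}$ is linear in $h$ up to $O(\Gamma g^{1/2}|h|^2)$.
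\end{lemma}

\begin{proof}
Let $\mathsf P$ have the blocks $\cU(\tau,\sigma)\exp(-i\delta\sum_{\sigma<\tau'\le\tau}h(\cdot,\tau'))$ for $n\le\sigma\le\tau<n+1$, and no others. It is triangular with identity diagonal, so $\det\mathsf P=1$. Direct multiplication gives
\[
e^{i\chi}(1-e^{-i\delta h}\cS)\,\mathsf P\,e^{-i\chi}=\begin{pmatrix}1-\sA\circ e^{-i\Theta}&-\sB\\ \sK_0&1+\sK_1\end{pmatrix}\;.
\]
Here $\sB$ has the kernel $\cU e^{-i\Theta}$ for $n<\sigma<\tau=n+1$. The operators $\sK_0$ and $\sK_1$ have the kernel
\[
\cU e^{-i\Theta}\big(e^{i\delta(h(x,\tau)-h(y,\tau))}-1\big)\qquad\text{for }n\le\sigma<\tau<n+1\;.
\]
For $h=0$ this shows $\det(1-\cS)=\det(1-\sA)$. Add $\sB$ times the second row to the first, and multiply by $\sG\oplus1$ from the right. We obtain the claimed formula with
\[
X_{\mathrm{err}}=\begin{pmatrix}\sB\sK_0\sG&\sB\sK_1\\ \sK_0\sG&\sK_1\end{pmatrix}\;.
\]

We have $\|\sB\|\le C$. From $\int\hb_t(x)^2|x|^2\di x\le Ct^{-1/2}$ and \eqref{eq:offset} we get $\|\sK_i\|_{\HS}\le C\|\nabla h\|_2$. By \eqref{eq:good1} and Minkowski's inequality, every kernel $Y$ obeys
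\begin{equation}\label{eq:YG}
\|Y\sG\|_{\HS}\le\|Y\|_{\HS}+\Gamma\,\big\|\,\|Y(z,\cdot)\|_1\big\|_{L^2_z}\;.
\end{equation}
Thus $\|\sK_0\sG\|_{\HS}\le C\Gamma\|\nabla h\|_2$, and \eqref{eq:norm} gives the norm bound.

The operators $\sK_1$ and $\sB\sK_0$ advance time and have no trace. The kernel of $\sG-1=\sA+(\sG-1)\sA$ is bounded by $C\Gamma$. By \eqref{eq:Theta}, the kernel of $\sB\sK_0$ differs from its linearization by at most $C|h|\|\nabla h\|_2$ in $L^1$. This proves the last claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:det}}

For $y\in\CC$ we have $\log|1+y|\le\re(y-y^2/2)+C\psi(|y|)$, where $\psi(t):=t^3/(1+t)$ is convex and increasing. Hence, with $\lambda_j$ the eigenvalues of $X$,
\begin{equation}\label{eq:logdet}
\log|\det(1+X)|\le\re\big(\tr X-\tfrac12\tr X^2\big)+C\sum_j\psi(|\lambda_j|)\;.
\end{equation}
If $X$ is similar to $X'+X''$, the inequalities of Weyl and Fan \cite[Ch.~1]{Sim05} give
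\begin{equation}\label{eq:weyl}
\sum_j\psi(|\lambda_j|)\le C\big(\|X'\|\,\|X'\|_{\HS}^2+\|X''\|_{\HS}^2\big)\;.
\end{equation}

\noindent\underline{Splitting the field:}
Write $\cA=\cA_>+\sum_{Q\le1/8}\cA_Q$. For $\cA_>$, the right-hand side of \eqref{eq:Theta} is at most $C\|\nabla h\|_2^2\le Cg|h|^2$. Reconstruct $\cA_Q$ from its grid values with the filter $\zeta(|q|/2Q)$. Separating the terms with $|\ell_\alpha(h)|\le1$ from the others gives $\cA_Q=\cA_Q'+\cA_Q''$. Both parts have Fourier support in $|q|\le4Q$, and
\[
\|\cA_Q'\|_\infty\le CbQ\;,\qquad\|\cA_Q'\|_2\le C|h|\;,\qquad\|\cA_Q''\|_2^2\le C\beta^2\cL(h)\;.
\]
There are $O(\log\beta)$ values of $Q$. So \eqref{eq:Theta} yields, for the kernels from time $n$ to $n+1$,
\begin{equation}\label{eq:R}
\sum_n\int\hb_1(x-y)\min\{\Theta^2,|\Theta|^3\}\,\di x\,\di y\le R:=b^{1/2}|h|^2+g^{-M}\cL(h)\;.
\end{equation}

\noindent\underline{The first two orders:}
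Define
\[
X_s:=i(\sA\circ\Theta)\sG\oplus0\;,\qquad\mathcal Q_s:=\tfrac12\tr\big((\sA\circ\Theta^2)(\sG-1)\big)-\tfrac12\tr X_s^2\;.
\]
By Lemma~\ref{lem:ratio}, \eqref{eq:YG} and \eqref{eq:R}, we have $\|X_s\|_{\HS}\le C\Gamma|h|$, $\|X-X_s\|_{\HS}\le C\Gamma R^{1/2}$, and
\begin{equation}\label{eq:second}
\tr X-\tfrac12\tr X^2=(\text{a linear function of }h)+\mathcal Q_s+O\big(\Gamma^2(R+|h|R^{1/2})\big)\;.
\end{equation}
Replace $h$ by $th$ and let $t\to0$. This identifies the linear function as the derivative of the logarithm of the determinant. At $s=0$ it also gives
\[
\mathcal Q_0=-\tfrac12\langle h,\Pi h\rangle+O(\Gamma^2b^{1/4}|h|^2)\;.
\]
Both $X_s$ and $\mathcal Q_s$ are holomorphic for $|s|\le g^{-1/9}$. By the Schwarz lemma,
\[
\|X_1-X_0\|_{\HS}\le Cg^{1/9}\Gamma|h|\;,\qquad|\mathcal Q_1-\mathcal Q_0|\le Cg^{1/9}\Gamma^2|h|^2\;.
\]
So at $s=1$ we may replace $\mathcal Q_s$ in \eqref{eq:second} by $-\frac12\langle h,\Pi h\rangle$. This cancels the quadratic term in \eqref{eq:V}.

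\medskip
\noindent\underline{The remainder:}
At $s=0$, the operator $\sG_0$ is a Fourier multiplier bounded by $C/d(k)$, where now $|k_0|\le\pi$. Up to an operator of Hilbert--Schmidt norm $C\Gamma R^{1/2}$, the operator $X$ at $s=1$ equals
\[
\sum_Qi\big(\sA_0\circ\Theta[\cA_Q']\big)\sG_0\,\mathbf 1(d>b^{1/2}Q)+\sum_Qi\big(\sA_0\circ\Theta[\cA_Q]\big)\sG_0\,\mathbf 1(d\le b^{1/2}Q)\;.
\]
We conjugate with $d^{-\theta}\oplus1$, where $\theta:=1/(2000A)$. Since $T\le d\le1$, this increases norms by at most a factor $C\Gamma$. The first sum becomes an operator $X'$ with $\|X'\|\le C\Gamma^2b^{1/2}$ and $\|X'\|_{\HS}\le C\Gamma^3|h|$. After conjugation, the squared Hilbert--Schmidt norm of a term in the second sum is at most
\[
C\int\di q\,|\hat\cA_Q(q)|^2\int_{d(k)\le b^{1/2}Q}\frac{\di k}{d(k)^{2-2\theta}\,d(k+q)^{2\theta}}\;.
\]
If $|q_0|\ge Q/4$, then $d(k+q)\ge cQ$. Otherwise $|\bq|\ge Q/4$, and as the direction of $\bk$ varies, $|\bk+\bq|^2$ is uniformly distributed over an interval of length at least $cQ$. In both cases the angular average of $d(k+q)^{-2\theta}$ is at most $CQ^{-2\theta}$. Lattice sums are comparable to integrals here, because $d\ge T\gg L^{-1}$. The inner integral is therefore at most $Cb^\theta$, and \eqref{eq:weyl} gives
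\[
\sum_j\psi(|\lambda_j|)\le C\Gamma^8R+Cb^\theta(\log\beta)^2|h|^2\;.
\]
Insert this and \eqref{eq:second} into \eqref{eq:logdet}. Since $|h|R^{1/2}\le b^{1/4}|h|^2+b^{-1/4}R$ and $\Gamma^8b^{1/4}\to0$, the proposition follows.\qed

\section{Evaluation of the Partition Function}\label{sec:Z}

\begin{proposition}[Partition function]\label{prop:Z}
With $Z_*:=\exp(\beta L^3\sum_{n=0}^{n_*}P_n)$, we have $Z(\mu_{n_*})=(1+o(1))Z_*$ as $g\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:pert} from Proposition~\ref{prop:Z}]
Choose $A\ge15(C_0+n)$ and then $n_*\ge n$. By Proposition~\ref{prop:graphs}, $\nu_j$ and $P_j$ are $O(g^{n/3})$ for $n<j\le n_*$. Now apply Proposition~\ref{prop:reg}, including the Lipschitz bound.
\end{proof}

\subsection{A Complex Laplace Principle}

\begin{lemma}[Laplace principle]\label{lem:laplace}
Let $B$ be a Brownian motion in $\RR^n$. Let $F$ be entire on $\CC^n$ with $|F(x+iy)|\le C_ye^{\vartheta|x|^2/2}$, where $\vartheta<1$ and $C_y$ is locally bounded. Let $\di u=\sH\,\di B$ be a $\CC^n$-valued martingale with $\sH$ continuous, and put
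\[
\Phi:=B_1+\int_0^1u\,\di t\;,\qquad\cE(u):=\exp\Big(-\int_0^1u\cdot\di B-\frac12\int_0^1u\cdot u\,\di t\Big)\;.
\]
Suppose that on an event $\cG$ the processes $u$ and $\sH$ are bounded by some constant, that $\int_0^1\|\sH\|^2\di t\le m^2$, and that, for a number $\mathcal Z$,
\begin{equation}\label{eq:OPI}
|F(\Phi+h)\cE(u)|\le\mathcal Z\exp\big(\re u_1\cdot h+\tfrac14|h|^2\big)\qquad\text{for all }h\in\RR^n\;.
\end{equation}
If $\kappa:=2(1+m)^2$ satisfies $\kappa\PP(\cG^c)<1$, then
\[
\big|\EE F(B_1)-\EE[F(\Phi)\cE(u)\mathbf 1_\cG]\big|\le5\kappa\,\PP(\cG^c)\,\mathcal Z\;.
\]
\end{lemma}

\begin{proof}
We add a real drift which removes the weight of the paths outside $\cG$. Let $\pi_t:=\EE_t\mathbf 1_\cG$, and let $t_0$ be the first time with $\pi_t=1-1/\kappa$. By Doob's inequality, $\PP(t_0\le1)\le\kappa\PP(\cG^c)$. Set $\lambda_t:=0$ for $t<t_0$. For later times define $\lambda$ by $\di\pi=\pi\lambda\cdot\di B$, as long as $\pi>0$. Then
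\begin{equation}\label{eq:logpi}
\int_0^t\lambda\cdot\di B-\frac12\int_0^t|\lambda|^2\di t'\le-\log(1-1/\kappa)\;,
\end{equation}
because the left-hand side is $\log(\pi_t/\pi_{t_0})$ for $t\ge t_0$. Define $\eta$ by
\[
\dot\eta=(\re\sH)^{\mathsf T}\eta-\kappa\lambda\;,\qquad\eta_0=0\;.
\]
For $j\ge1$, let $t_j$ be the first time with $\int_0^t|\lambda|^2=j$, or $1$ if there is none. Up to $t_j$ we have $\pi>0$, so the bounds on $u$ and $\sH$ hold up to that time. The events $\{t_j=1\}$ increase to $\cG$ almost surely. Put
\[
w:=(u+\dot\eta)\mathbf 1(t\le t_j)\;,\qquad\Xi_j:=F\Big(B_1+\int_0^1w\,\di t\Big)\cE(w)\;.
\]

Under the probability measure $\QQ_j:=\cE(\re w)\PP$, the process $X:=B+\int\re w$ is a Brownian motion. Let $F_t:=\EE F(\cdot+B_{1-t})$. By It\^o's formula and holomorphy,
\[
F_t\Big(X_t+i\int_0^t\im w\Big)\exp\Big(-i\int_0^t\im w\cdot\di X+\frac12\int_0^t|\im w|^2\Big)
\]
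is a local $\QQ_j$-martingale. It is dominated by the conditional expectation of $Ce^{\vartheta|X_1|^2/2}$, where in this proof $C$ is any finite constant independent of $j$. Therefore
\begin{equation}\label{eq:gir}
\EE\,\Xi_j=\EE F(B_1)\;,\qquad\EE\big[|\Xi_j|\mathbf 1(t_j<1)\big]\le C\,\EE_{\QQ_j}\big[e^{\vartheta|X_1|^2/2}\mathbf 1(t_j<1)\big]\;.
\end{equation}
Let $y(t):=\EE_{\QQ_j}\int_0^{t\wedge t_j}|\lambda|^2$. Insert $\di B=\di X-\re w\,\di t$ into \eqref{eq:logpi}, take expectations, and use $|\eta_t|^2\le C\int_0^t|\lambda|^2$. This gives $(\kappa-1)y(t)\le C+C\int_0^ty$. By Gr\"onwall's lemma $\QQ_j(t_j<1)\le C/j$, so the right-hand side of the inequality in \eqref{eq:gir} tends to zero.

On $\{t_j=1\}$ we use \eqref{eq:OPI} with $h=\eta_1$, together with
\[
u_1\cdot\eta_1=\int_0^1u\cdot\dot\eta\,\di t+\int_0^1\eta\cdot\sH\,\di B\;,\qquad\sup_t|\eta_t|\le\|\dot\eta\|_2\;,\qquad\kappa\|\lambda\|_2\le(1+m)\|\dot\eta\|_2\;.
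\]
With \eqref{eq:logpi}, we find
\[
|\Xi_j|\le\mathcal Z\exp\Big(\kappa\int_0^1\lambda\cdot\di B-\frac14\|\dot\eta\|_2^2\Big)
\le4\mathcal Z\exp\Big(\frac\kappa2\|\lambda\|_2^2-\frac14\|\dot\eta\|_2^2\Big)\le4\mathcal Z\;.
\]
Moreover, $\Xi_j=F(\Phi)\cE(u)$ unless $t_0\le1$, and $|F(\Phi)\cE(u)|\le\mathcal Z$ on $\cG$. Letting $j\to\infty$ proves the claim.
\end{proof}

\subsection{Small Fields}

With $M$ from Proposition~\ref{prop:det}, choose an integer $r$ such that $g^{-M}b^{2r}\beta L^3\le g$. For a complex source $J$ define
\[
U(\phi):=2g^{-M}\sum_\alpha\ell_\alpha(\phi)^{2r}\;,\qquad
Z_U(J):=\EE_v\big[\det(1-\cS(\phi,\nu(1)))\,e^{-U(\phi)+\langle J,\phi\rangle}\big]\;.
\]
Let $Z_0(J)$ be the same expression without $U$, so that $Z_0(0)=Z(\mu_{n_*})$. We call $f$ \emph{static} if it is real, independent of time, and has Fourier support in $|\bq|\le\frac14$. For such $f$ we use the seminorm
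\[
\|f\|_*:=\sup\Big\{\int f\psi\,\di x\;:\;\psi\text{ real},\ \|\zeta(|\nabla|/Q)\psi\|_\infty\le2b^2Q\text{ for all dyadic }Q\le\tfrac14\Big\}\;.
\]

\begin{lemma}[Small fields]\label{lem:small}
We have $Z_U(0)=(1+o(1))Z_*$, and $|Z_U(if)|\le3Z_*e^{\beta\|f\|_*}$ for every static $f$.
\end{lemma}

\begin{proof}
Put $F:=\exp(\cV_1-U+i\langle f,\cdot\rangle)$. Changing the covariance from $\hat v$ to $W$ gives
\[
Z_U(if)=e^{\beta L^3(P_0+P_1-\tilde P_1)}\,\EE F(B_1)\;.
\]
The function $F$ is entire. It obeys the growth condition of Lemma~\ref{lem:laplace}, because the determinant and $e^{-U}$ are bounded for bounded $\im\phi$, and $W\Pi<1$. Removing from $\cG$ an event of negligible probability, we may assume that $u$ and $\sH$ are bounded on $\cG$.

On $\cG$ we have $|\ell_\alpha(\Phi)|\le b$. Thus $\re\ell_\alpha(\Phi+h)^{2r}\ge\frac12\ell_\alpha(h)^{2r}-C_rb^{2r}$, and
\[
U(\Phi)=O(g)\;,\qquad\re U(\Phi+h)\ge g^{-M}\cL(h)-Cg\;.
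\]
The time average of $\im\Phi$ is an admissible $\psi$ in the definition of $\|f\|_*$. Hence $|e^{i\langle f,\Phi+h\rangle}|\le e^{\beta\|f\|_*}$. Proposition~\ref{prop:det} and \eqref{eq:good2} now give \eqref{eq:OPI} with
\[
\mathcal Z=2\exp\Big(\beta L^3\sum_{n=1}^{n_*}\tilde P_n+\beta\|f\|_*\Big)\;.
\]
Since $\kappa\PP(\cG^c)$ is negligible, both claims follow from Lemma~\ref{lem:laplace} and \eqref{eq:good2}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Z}}

It remains to remove $U$. Let $\rho$ be the density operator, and let $J=j+if$ with real functions $j,f$ of $z$. Write the determinant as a trace over Fock space. The Gaussian integral at time $\tau$ produces
\[
\exp\Big(\frac\delta2\int j_\tau\,v*j_\tau\Big)\exp\Big(-\frac\delta2\int(\rho-f_\tau)\,v*(\rho-f_\tau)\Big)
\]
times a unitary multiplication operator, where $f_\tau:=f(\cdot,\tau)$. Split each of the positive factors in the trace into two square roots. H\"older's inequality for traces, with $2\beta/\delta$ equal exponents, gives
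\begin{equation}\label{eq:holder}
|Z_0(j+if)|\le e^{\frac12\langle j,\hat vj\rangle}\prod_\tau Z_0(if_\tau)^{\delta/\beta}\le Z^\sharp\exp\Big(\frac12\langle j,\hat vj\rangle+\delta\sum_\tau\|f_\tau\|_*\Big)\;.
\end{equation}
Here each $f_\tau$ is regarded as a static source, and
\[
Z^\sharp:=\sup_{f\text{ static}}Z_0(if)e^{-\beta\|f\|_*}\le\det(1-\cS(0,\nu(1)))<\infty\;.
\]

Write $\ell_\alpha=\langle f_\alpha,\cdot\rangle$. By \eqref{eq:gauge}, $f_\alpha$ is real, has Fourier support in $Q/2\le|q|\le2Q$, and has a symbol that is smooth on the scale $Q$ and bounded by $C|\bq|/(bQ^2)$. Hence $\|f_\alpha\|_1\le C/(bQ)$. Using also Plancherel's theorem on the grids, we find, for some $C_1\ge1$ and all real $y_\alpha$,
\begin{equation}\label{eq:bessel}
\delta\sum_\tau\|f_\alpha(\cdot,\tau)\|_*\le C_1b\;,\qquad
\Big\langle\sum_\alpha y_\alpha f_\alpha,\hat v\sum_\alpha y_\alpha f_\alpha\Big\rangle\le Cgb^{-2}\sum_\alpha y_\alpha^2\le b^2\sum_\alpha y_\alpha^2\;.
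\end{equation}
Let $\eta:=2g^{-M}(C_1b)^{2r}$. The function $(1-e^{-\eta y^{2r}})/\cosh(y/2)$ is holomorphic for $|\im y|\le2$, with $L^1$-norm $O(\eta)$ on horizontal lines. By Fourier inversion,
\[
1-e^{-2g^{-M}\ell_\alpha^{2r}}=\sum_\pm\int\varphi(t)\exp\Big(\big(\pm\tfrac12+it\big)\frac{\ell_\alpha}{C_1b}\Big)\di t\;,\qquad|\varphi(t)|\le C\eta e^{-2|t|}\;.
\]
Expand $e^{-U}=\prod_\alpha(1-(1-e^{-2g^{-M}\ell_\alpha^{2r}}))$. By \eqref{eq:holder} and \eqref{eq:bessel}, a term with $n$ nontrivial factors contributes at most $(C\eta)^nZ^\sharp e^{\beta\|f\|_*}$ to $Z_U(if)$. Since $\eta\beta L^3\le Cg$, we obtain for every static $f$
\[
|Z_0(if)-Z_U(if)|\le Cg\,Z^\sharp e^{\beta\|f\|_*}\;.
\]
With Lemma~\ref{lem:small}, taking the supremum over $f$ gives $Z^\sharp\le4Z_*$. Taking $f=0$ then gives $Z_0(0)=(1+o(1))Z_*$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A function is \emph{constructible} if it is a finite sum of products of globally subanalytic functions and logarithms of positive globally subanalytic functions. By \cite[Theorem~1.3]{CM11}, if $F(g,y)$ is constructible and integrable in $y\in\RR^n$ for every $g$, then $\int F(g,y)\,\di y$ is constructible. Subanalytic functions of one variable have Puiseux expansions. A constructible function of small $g>0$ therefore equals, up to $O(g^K)$ for any given $K$, a finite linear combination of terms $g^\gamma(\log g)^j$ with $\gamma\in\QQ$ and $j\in\mathbb N_0$. We call such a combination a \emph{power-log sum}.

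\begin{lemma}[Expansion of the coefficients]\label{lem:coeff}
Let $n,K\in\mathbb N$. If $A$ is large enough, then $\mu_n$ and $P_0+\ldots+P_n$ are power-log sums up to $O(g^K)$.
\end{lemma}

\begin{proof}
\underline{Intermediate cutoffs:}
Let $\varkappa:=g^{2K+2}$. In all graphs, multiply $\cC$ by $\min\{1,d/\varkappa\}^2$, and multiply short and long lines by $\zeta_0(\varkappa|\bq|)-\zeta_0(|\bq|/\varkappa)$. Redefine the counterterms by \eqref{eq:ren}. The bounds of Section~\ref{sec:graphs} persist. We claim that $\nu_j$, $\Sigma_j$ and $P_j$ ($j\ge2$ for the latter) change by $\prec\varkappa^{1/2}$, and that $\cD_j$ changes by $\prec\varkappa^{1/2}\fc^2$.

The last statement is clear for $\cD_0$. For the induction step, telescope the difference of two skeletons. If it falls on an edge, choose the two trees to avoid that edge, as in Lemma~\ref{lem:self}. If it falls on a counterterm, use the induction hypothesis. The change of a short line obeys \eqref{eq:short} with an extra factor $\varkappa^{1/2}$. The change of a long line is supported in $|\bq|\ge1/\varkappa$, where \eqref{eq:long} gains $\varkappa^{1/2}$, and in $|\bq|\le2\varkappa$, where Lemma~\ref{lem:trees} gains $\varkappa^2$. This proves the claim.

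For the lowest orders, note that $P_0=\frac2{15\pi^2}+O(T)$ and that $v(0)-\vs(0)$ is a constant times $g$, up to $O(T)$. By \eqref{eq:Pi}, $T\sum_{q_0}\Pi(q)$ is at most the free density, and equals it up to an exponentially small error for $|\bq|\ge3$. Hence
\begin{equation}\label{eq:P1}
P_1=\rho_0\nu_1-\frac12\int\big(\log(1+\hat v\Pi)-\hat\vs\Pi\big)\di q+O(T)\;.
\end{equation}
The integral is $O(g)$, and restricting it to $\varkappa\le|\bq|\le1/\varkappa$ changes it by $O(\varkappa)$.

\medskip
\noindent\underline{Zero temperature and continuous time:}
In this step, the exponents $C$ and $c$ depend only on $n$. Write each modified graph in momentum space, using as variables some of the boson momenta and the momentum of one $\cC$-line in each loop. By the proof of Lemma~\ref{lem:cluster}, each boson line with its two legs is bounded by $\varkappa^{-C}\langle q_0\rangle^{-2}$. Each $\cC$-line is bounded by $\varkappa^{-C}\langle k\rangle^{-10}$. Restricting all variables to a ball of radius $R$ thus costs $\varkappa^{-C}/R$.

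As $\delta\to0$, the operator $\cT$ becomes
\[
e^{i\chi}\,100^{12}\big(99+\partial_\tau-\Delta-\nu+i\phi\big)^{-12}e^{-i\chi}\;.
\]
As $T\to0$, the cutoff in \eqref{eq:gauge} becomes $\mathbf 1(|\bq|\le1)$. The limiting vertices are therefore semialgebraic functions of the momenta. On $\varkappa\le|\bq|\le2/\varkappa$, the function \eqref{eq:Lind} has $C^{1/2}$-norm at most $\varkappa^{-C}$. By the averaging formula in the proof of Lemma~\ref{lem:Pi}, it follows that $|\Pi-\Pi_0|\le\varkappa^{-C}T^{1/2}$ there.

So the integrand differs from its limit by at most $(R/\varkappa)^CT^{1/2}$, outside the thin shells $1\le|\bq|\le1+T$. The limit is $\frac12$-H\"older continuous in the frequencies, with constant $(R/\varkappa)^C$. Take for $R$ a small power of $\beta$. Then replacing the integrand by its limit and the frequency sums by integrals costs $\varkappa^{-C}T^c$, which is $O(g^K)$ for large $A$. The same applies to \eqref{eq:P1}.

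\medskip
\noindent\underline{Constructibility:}
The limiting integrands are built from functions that are semialgebraic in $g$ and the momenta, and from $g/(|\bq|^2+g\Pi_0)$ and $\log(1+g\Pi_0/|\bq|^2)$. For $|\bq|\le1$, the argument of the logarithm in \eqref{eq:Lind} lies in $[1,9]$, and $\arctan$ is globally subanalytic. So $\Pi_0$ is globally subanalytic there, and both functions are constructible. For $|\bq|\ge1$, the function $\Pi_0$ is bounded and constructible. There we replace both functions by their Taylor polynomials in $g$ of sufficiently high degree. By \cite{CM11}, applied to real and imaginary parts, all resulting integrals are constructible in $g$. The counterterms and the $P_j$ are polynomials in these integrals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $K$. In this proof $L$ is an arbitrary side length, which tends to infinity first. By Theorem~\ref{thm:pert} with $n=3K$, Lemma~\ref{lem:coeff} and the Lipschitz bound, there are power-log sums $\tilde\mu(g)\to1$ and $\tilde p(g)\to\frac2{15\pi^2}$ with
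\[
\limsup_{L\to\infty}|p_L(\tilde\mu(g),g)-\tilde p(g)|\le Cg^K\;.
\]
By scaling, $p_L(\mu,g)=\mu^{5/2}p_{L\sqrt\mu}(1,g/\sqrt\mu)$. The equation $t=g\tilde\mu(g)^{-1/2}$ can be solved for $g$ by iteration. Each step gains a fixed positive power of $t$, so the solution is a power-log sum in $t$ to any order. Consequently there is a power-log sum $\varpi$ such that, for $\mu\in[\frac12,2]$,
\[
\limsup_{L\to\infty}|p_L(\mu,g)-\mathfrak p(\mu)|\le Cg^K\;,\qquad\mathfrak p(\mu):=\mu^{5/2}\varpi(g/\sqrt\mu)\;.
\]
As $g\to0$, the function $\mathfrak p$ tends to $\frac2{15\pi^2}\mu^{5/2}$ in $C^2$. The equation $\mathfrak p'(\mu_g)=\rho_0$ thus has a solution $\mu_g\to1$. Again by iteration, $\mu_g$ and $e(g):=\mu_g\rho_0-\mathfrak p(\mu_g)$ are power-log sums to any order.

Let $N=\rho_0L^3$. The definition of $p_L$ gives $L^{-3}\inf\sigma(H_N)\ge e(g)-Cg^K$ for large $L$. For the upper bound, take a minimizer for $p_L$ at $\mu=\mu_g+C'g^{K/2}$, with $N'$ particles. Then $N'/L^3$ is a subgradient of the convex function $p_L$, so $N'/L^3=\mathfrak p'(\mu)+O(g^{K/2})$. For large $C'$ this gives $N\le N'\le N(1+Cg^{K/2})$. Use the reduced $N$-particle density matrix of the minimizer as a trial state. This multiplies the kinetic energy by $N/N'$ and the interaction energy by $N(N-1)/(N'(N'-1))$. Both energies are $O(L^3)$, so
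\[
L^{-3}\inf\sigma(H_N)\le e(g)+Cg^{K/2}\;.
\]
In the original units the energy per particle is $k_{\mathrm F}^2N^{-1}\inf\sigma(H_N)$, and $g$ is a constant times $r_s$. Since $K$ is arbitrary and the coefficients of a power-log expansion are unique, \eqref{eq:main} follows.
\end{proof}

\appendix

\section{Removal of the Regularization}\label{app}

In this appendix, constants do not depend on $A$. We call a periodic pair potential \emph{admissible} if its torus has side at least $\beta$, and if its Fourier coefficients equal $g/|\bq|^2$ except at no more than $Cg^{-3}$ lattice points. These points must lie in $|\bq|\le2T$, the coefficients there must lie in $[0,g/|\bq|^2]$, and the zero mode must vanish. The Coulomb potential is admissible, and so is $v$ without the factor $\zeta_1$.

\subsection{Comparison of Tori}

\begin{lemma}[Comparison]\label{lem:compare}
The pressures of two admissible potentials differ by at most $g^{-C}T^{1/15}$.
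\end{lemma}

\begin{proof}
We denote the first potential by $v$ and its side length by $L$. We use the localization of fermionic states \cite{Lew11}: for $0\le\chi\le1$, every state has a localized version whose reduced density matrices are multiplied by $\chi$ in each variable.

\medskip
\noindent\underline{A priori bounds:}
Let $\rho=N/L^3$, and let $Y\ge0$ be the periodic Yukawa potential with coefficients $g/(|\bq|^2+\lambda^2)$, where $\lambda:=g^{-1}(1+\rho)^{1/3}$. We have $\hat v\ge\hat Y$ outside the exceptional set. Therefore
\begin{equation}\label{eq:stab}
\sum_{i<j}(v-Y)(x_i-x_j)\ge-CL^3\big(g\lambda\rho+g^{-2}\lambda^{-2}\rho^2\big)\ge-CL^3(1+\rho)^{4/3}\;.
\end{equation}
Take a translation-invariant minimizer, possibly mixed, with a definite particle number. Let $t$ be its kinetic energy density and $\rho_2(x-y)$ its pair density. Its energy is at most that of the vacuum, and $t\ge c\rho^{5/3}-C$. Hence $\rho+t+\int Y\rho_2\le C$. This bounds the second moment of the particle number in cubes of diameter $g$. By the Cauchy--Schwarz inequality,
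\begin{equation}\label{eq:rho2}
\sup_{x_0}\int_{|x-x_0|\le1}(1+|x|^{-1})\rho_2(x)\,\di x\le g^{-C}\;.
\end{equation}

\noindent\underline{Lower bound:}
Tile the second torus by cubes of side $\ell\asymp\beta^{1/10}$, and cut each cube into $24$ congruent tetrahedra. Let $r:=\ell^{-1/3}$, and let $\triangle$ be a tile shrunk by the factor $1-Cr/\ell$. Let $\mathsf h$ be the spherical average of $|\triangle\cap(\triangle+x)|/|\triangle|$, and put $w(x):=g\mathsf h(x)/(4\pi|x|)$. As observed by Graf and Schenker \cite{GS95}, $\mathsf h$ is an average of functions $(1-|x|/R)_+^3$ with $R\asymp\ell$. Its second radial derivative is thus non-negative and non-increasing, which gives
\[
0\le\frac g{|\bq|^2}-\hat w(\bq)=\frac g{|\bq|^3}\int_0^\infty\mathsf h''(y)\sin(|\bq|y)\,\di y\le C\min\big\{|\bq|^{-2},\ell^{-2}|\bq|^{-4}\big\}\;.
\]
Put $S(\bq):=L^{-6}\langle|\sum_je^{i\bq\cdot x_j}|^2\rangle$. Dropping the modes $|\bq|>2T$ of $v-w$ costs only their self-energy. So the first pressure $p$ satisfies
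\begin{equation}\label{eq:GS}
-p\ge t-\mu\rho+\frac12\int w\rho_2-\frac12\hat w(0)\sum_{|\bq|\le2T}S(\bq)-\frac C\ell\;.
\end{equation}

Localize the state with a function $\chi$ that is supported in a cube of side $\ell^4-C\ell$ and equals $1$ on a cube of side $\ell^4-2C\ell$. Regard the result as a state on the torus of side $\ell^4$, average it over translations, and decompose it by particle number. We obtain a random translation-invariant state, with data $\tilde\rho$, $\tilde t$ and $\tilde\rho_2$. It satisfies
\[
\EE\tilde\rho=\rho+O(\ell^{-3})\;,\qquad\EE\tilde t\le t+C/\ell\;,\qquad\EE\tilde\rho_2\le\rho_2\quad\text{near the support of }w\;.
\]
Moreover,
\[
g^{-C}\ge\EE\tilde\rho^2\ge\ell^{-24}\sum_\bq|\widehat{\chi^2}(\bq)|^2S(\bq)\ge(1-C\ell^{-3})\sum_{|\bq|\le2T}S(\bq)\;.
\]
Since $\hat w(0)\le C\ell^2$, we conclude that
\begin{equation}\label{eq:lower}
-p\ge\EE\Big[\tilde t-\mu\tilde\rho+\frac12\int w\,(\tilde\rho_2-\tilde\rho^2)\Big]-g^{-C}/\ell\;.
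\end{equation}

\noindent\underline{Trial state:}
Let $\varphi$ be a radial probability density of width $r$ with smooth square root. Localize the random state with $(\mathbf 1_\triangle*\varphi)^{1/2}$, averaging over its orientation relative to $\triangle$. For each value of $\tilde\rho$, place independent copies of the result in all tiles of the second torus. Their supports are disjoint. We claim that the expected energy density is $1+O(r/\ell)$ times the expectation in \eqref{eq:lower}, up to four errors.
\begin{itemize}
\item The localization costs $C/(r\ell)$ in kinetic energy.
\item For $|x|\le C\ell$, the second potential differs from $g/(4\pi|x|)$ by $O(T)$. By \eqref{eq:rho2}, this costs $g^{-C}T\ell^3$.
\item The function $\mathsf h$ is replaced by $\mathsf h*\varphi*\varphi$. The difference is $O(r/\ell)$ everywhere and $O(r^2/(\ell|x|))$ for $|x|\ge1$. By \eqref{eq:rho2}, this costs $g^{-C}r^2$.
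\item The mean density is $\ell$-periodic and equals $\tilde\rho$ except within distance $Cr$ of the faces. Its direct energy per volume is at most $C\tilde\rho^2r^2$.
\end{itemize}
Indeed, by independence, the interaction energy is the direct energy of the mean density plus the contributions of $\tilde\rho_2-\tilde\rho^2$ within single tiles. The second pressure is thus at least $p-g^{-C}\ell^{-2/3}$. Exchanging the two potentials proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reg}}

The bounds on minimizers were obtained above. By Lemma~\ref{lem:compare}, it remains to compare $\log Z$ with the pressure of $v$ without the factor $\zeta_1$.

Since $\zeta_1$ is positive definite, the argument for \eqref{eq:stab} also gives $V\ge-CL^3(1+\rho)^{4/3}$. Put $H_0:=H_{\kin}-\mu\mathcal N$ and $\mathbf T:=e^{-\delta H_0/2}e^{-\delta V}e^{-\delta H_0/2}$. In the $N$-particle sector,
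\[
\Tr_N\mathbf T^{t/\delta}\le e^{CtL^3(1+\rho)^{4/3}}\Tr_Ne^{-tH_0}\;.
\]
For large $C_2$, the sectors with $N>C_2L^3$ therefore contribute at most $2$ to $Z\ge1$. In the other sectors,
\[
\|\mathbf T\|^{\beta/\delta}\le\Tr_N\mathbf T^{\beta/\delta}\le e^{CL^3}\|\mathbf T\|^{(\beta-1)/\delta}\;.
\]
There, $\|\nabla v\|_\infty\le C\Lambda^2$ and the Feynman--Kac formula give $\|\mathbf T-e^{-\delta(H_0+V)}\|\le C\delta^{3/2}\Lambda^3$. So $-\delta^{-1}\log\|\mathbf T\|$ is the ground state energy of $H_0+V$ in that sector, up to $O(1)$.

Finally, removing $\zeta_1$ changes $v$ by $O(\Lambda^{-1/2})$ in $L^2$. By the Sobolev inequality, it changes $V$ by at most $C\Lambda^{-1/2}N(H_{\kin}+N)$, and hence the ground state energy by $O(1)$. All these errors add up to $O(T)$ in $(\beta L^3)^{-1}\log Z$.\qed

\begin{remark}[Other definitions of the energy]\label{rem:UEG}
By \cite[Theorem~1]{LLS20}, the energy density $e_{\mathrm{UEG}}$ of the uniform electron gas is the limit, as $\ell\to\infty$, of the minimal kinetic plus indirect Coulomb energy per volume among states of density $\rho_0\mathbf 1_\triangle*\varphi$. Apply the proof of Lemma~\ref{lem:compare} at fixed $g$, with $\beta\to\infty$, to a Coulomb ground state of density $\rho_0$. Only the zero mode is exceptional, so the sum in \eqref{eq:GS} can be replaced by $\rho_0^2$, and the intermediate torus is not needed. This gives $e_{\mathrm{UEG}}\le\liminf_NL^{-3}\inf\sigma(H_N)$. Conversely, filling the tiles with almost minimizing states gives $e_{\mathrm{UEG}}\ge\mu\rho_0-\liminf_Lp_L(\mu,g)$. The two bounds in the proof of Theorem~\ref{thm:main} therefore apply to $e_{\mathrm{UEG}}$. Csirik \cite{Csi26} proved that $e_{\mathrm{UEG}}$ equals the energy density of Dirichlet jellium as defined in \cite{LN75}. So \eqref{eq:main} holds for both of these energies, and by \cite{CMZ26} its first terms are those of \eqref{eq:GB}.
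\end{remark}

\end{document}
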